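\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sn}{\mathfrak{S}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bRw}{\mathbf{R}^{\mathrm{w}}}
\newcommand{\Lam}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Loc}{\mathrm{Pol}_{\mathrm{loc}}}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
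\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}

\title[Cocenters for arbitrary quivers]{On the cocenter of the cyclotomic Hecke algebra of an arbitrary quiver}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finite quiver, with any number of loops. We prove that the cyclotomic quiver Hecke algebras of $\Gamma$ are symmetric over every commutative ring and for all parameters, and that their cocenters and centers are free of rank equal to the Euler characteristic of the corresponding Nakajima quiver variety. The Jordan quiver gives the Hecke algebras of type $G(r,1,n)$, for which the rank was found by Hu and Shi. For a family of these algebras which contains all the others as direct factors, we construct explicit bases of the algebra and of its cocenter. As applications, we determine for which geometric parameters the center consists of symmetric polynomials, and we recover the cohomology ring of every Nakajima quiver variety as the associated graded ring of a center.
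\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Gamma$ be a finite quiver with vertex set $I$, and let $h_{ij}$ be the number of arrows from $i$ to $j$. Loops are allowed. Fix $\alpha,\Lam\in\N^I$ and put $n=\sum_i\alpha_i$. Let $I^\alpha$ be the set of $\nu\in I^n$ in which each $i$ occurs $\alpha_i$ times. Let $R$ be a commutative ring.

\begin{dfn}\label{params}
A \emph{system of parameters} over $R$ consists of
\begin{itemize}
\item polynomials $P_{ij}(u,v)\in R[u,v]$, $i,j\in I$, of total degree $h_{ij}$, in which the coefficients of $u^{h_{ij}}$ and of $v^{h_{ij}}$ are units;
\item monic polynomials $f_i(u)\in R[u]$, $i\in I$, of degree $\Lam_i$.
\end{itemize}
It is \emph{of wreath type} if, for every $i$, we have $h_{ii}\geq1$ and the homogeneous component of $P_{ii}$ of degree $h_{ii}$ is divisible by $u-v$.
\end{dfn}

Let $\Pol=\bigoplus_{\nu\in I^\alpha}R[x_1,\dots,x_n]e(\nu)$, where the $e(\nu)$ are orthogonal idempotents. The symmetric group $\Sn_n$, with simple reflections $s_k$, permutes the $x_k$ and the $e(\nu)$. We call $\Sym=\Pol^{\Sn_n}$ the ring of symmetric polynomials. For $k\neq l$ put
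$$
p_{kl}=\sum_\nu P_{\nu_k\nu_l}(x_k,x_l)e(\nu),\qquad \eps_{kl}=\sum_{\nu_k=\nu_l}e(\nu),\qquad d_{kl}=\eps_{kl}(x_k-x_l)+1-\eps_{kl},
$$
and put $f(x_k)=\sum_\nu f_{\nu_k}(x_k)e(\nu)$. Let $\Loc$ be obtained from $\Pol$ by inverting the non-zero-divisors $p_{kl}$, $d_{kl}$ and $f(x_k)$. Set $\zeta_{kl}=p_{kl}/d_{kl}$.

\begin{dfn}\label{algebra}
The \emph{quiver Hecke algebra} $\HH_\alpha$ is the subalgebra of $\Loc\rtimes\Sn_n$ generated by $\Pol$ and the elements
$$
\tau_k=\zeta_{k,k+1}(s_k-\eps_{k,k+1}),\qquad 1\leq k<n .
$$
The \emph{cyclotomic quiver Hecke algebra} $\HH^\Lam_\alpha=\HH^\Lam_{\alpha,R}$ is its quotient by the two-sided ideal generated by $f(x_1)$.
\end{dfn}

If $\Gamma$ has no loops, these are the algebras of Khovanov--Lauda and Rouquier \cite{KL,Rou1} in symmetric type, written in their faithful polynomial representation. The algebras with loops go back to \cite{KOP,Rou2}, and their cyclotomic quotients categorify highest weight modules of generalized Kac--Moody algebras \cite{KKO}. For the Jordan quiver, with $\Lam=r$ and $P(u,v)=\xi u-v$, the elements $T_0=x_1$ and $T_k=\tau_k+\xi$ identify $\HH_\alpha^\Lam$ with the Hecke algebra of type $G(r,1,n)$ of \cite{AK}. The choice $P(u,v)=u-v+1$ gives its degenerate version.

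The \emph{cocenter} of an $R$-algebra $A$ is the $R$-module $\Tr(A)=A/[A,A]$. Let $\MM_{\Lam,\alpha}$ be the smooth Nakajima quiver variety of $\Gamma$ with dimension vector $\alpha$ and framing $\Lam$, and let $\chi$ denote the Euler characteristic. Our first main result is the following.

\begin{thm}\label{mainthm1}
Let $\Gamma$, $R$ and the parameters be arbitrary.
\begin{enumerate}
\item $\HH^\Lam_\alpha$ is a free $R$-module of finite rank and a symmetric $R$-algebra.
\item $\Tr(\HH^\Lam_\alpha)$ and $Z(\HH^\Lam_\alpha)$ are free $R$-modules of rank $\chi(\MM_{\Lam,\alpha})$.
\item For every commutative $R$-algebra $R'$, the map $R'\otimes_RZ(\HH^\Lam_{\alpha,R})\to Z(\HH^\Lam_{\alpha,R'})$ is an isomorphism.
\end{enumerate}
\end{thm}

For the Hecke algebra of type $G(r,1,n)$ with invertible cyclotomic parameters, (1) is due to Ariki--Koike and Malle--Mathas \cite{AK,MM}, and (2) and (3) were proved over domains by Hu and Shi \cite{HS}. Brundan \cite{Br} determined the center in the degenerate case. For quivers without loops, symmetry was proved by Shan, Varagnolo and Vasserot \cite{SVV}, and in finite type and characteristic zero the center was identified with $H^*(\MM_{\Lam,\alpha})$ in \cite{SVV,We}. Recently Hu, Mathas, Shi and Webster \cite{HMSW} embedded $H^*(\MM_{\Lam,\alpha})$ in the center for every quiver without loops, over any field. They proved equality for cycles, in the characteristics where \cite{Br,HS} supply the dimension of the center. We know of no earlier result on the rank for a connected quiver with loops other than the Jordan quiver.

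For parameters of wreath type we can say more. Put
$$
N_{ij}=h_{ij}+h_{ji}-2\delta_{ij}.
$$
These integers are non-negative when every vertex has a loop. For each $w\in\Sn_n$ fix a reduced expression $s_{k_1}\cdots s_{k_p}$ and put $\tau_w=\tau_{k_1}\cdots\tau_{k_p}$.

\begin{dfn}\label{parking}
A \emph{letter} is a triple $L=(b,i,m)\in\Z\times I\times\Z_{\geq1}$. We fix a total order on $I$ and order the letters lexicographically. If $L'=(b',i',m')$, put $N(L,L')=N_{ii'}\min(m,m')$. A word $L_1\cdots L_r$, where $L_c=(b_c,i_c,m_c)$, is \emph{admissible} if all the integers
\begin{equation}\label{exponents}
a_c=\Lam_{i_c}+\sum_{c'<c}N(L_{c'},L_c)-1-b_c
\end{equation}
are non-negative. A finite multiset of letters is \emph{parking} if all its letters have $b\geq0$ and it can be arranged into an admissible word. We write $\PP^\Lam_\alpha$ for the set of parking multisets with $\sum_{c:\,i_c=i}m_c=\alpha_i$ for all $i$.
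\end{dfn}

Given $B\in\PP_\alpha^\Lam$, arrange it into the lexicographically smallest admissible word. Let $k_c=1+m_1+\dots+m_{c-1}$ and define
\begin{equation}\label{theta}
\theta_B=e(i_1^{m_1},\dots,i_r^{m_r})\prod_{c=1}^r x_{k_c}^{a_c}\,\tau_{k_c}\tau_{k_c+1}\cdots\tau_{k_c+m_c-2}.
\end{equation}
Our second main result gives explicit bases.

\begin{thm}\label{mainthm2}
Suppose that the parameters are of wreath type.
\begin{enumerate}
\item The elements $x_1^{a_1}\cdots x_n^{a_n}e(\nu)\tau_w$, where $\nu\in I^\alpha$, $w\in\Sn_n$ and
$$
0\leq a_l<n_l(\nu,w):=\Lam_{\nu_l}+\sum_{k<l,\ w^{-1}(k)<w^{-1}(l)}N_{\nu_k\nu_l}\qquad(1\leq l\leq n),
$$
form an $R$-basis of $\HH^\Lam_\alpha$.
\item The classes of the elements $\theta_B$, $B\in\PP^\Lam_\alpha$, form an $R$-basis of $\Tr(\HH^\Lam_\alpha)$.
\end{enumerate}
\end{thm}

For the Jordan quiver $N=0$, so (1) has the shape of the Ariki--Koike basis and $\PP^\Lam_\alpha$ is the set of $\Lam$-multipartitions of $n$. For one vertex with two loops, $\Lam=1$ and $n=3$, the algebra has rank $36$. Its cocenter has rank $12+5+1$, the summands coming from the cycle types $(1^3)$, $(2,1)$ and $(3)$. We do not obtain explicit bases outside wreath type, and we do not treat non-symmetric Cartan data.

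The overall plan, an upper bound from cyclic shifts matched with a generic lower bound, is that of \cite{HS}, which builds on Geck and Pfeiffer \cite{GP}. Two further ideas are needed. The first is to add a loop with a generic parameter at every vertex. This makes an arbitrary $\HH_\alpha^\Lam$ a direct factor of an algebra of wreath type, in the way that the cyclotomic KLR algebras of type $A$ are blocks of Hecke algebras \cite{BK,Rou1}. The second is an exchange relation in the cocenter (Lemma \ref{exchange}). Two cycles of lengths $m$ and $m'$ can be moved through each other without ever crossing more than $2\min(m,m')$ times. The relation yields a spanning set whose generating function is exactly Hausel's formula \cite{Ha} for the Betti numbers of $\MM_{\Lam,\alpha}$. For the lower bound we use the characteristic zero case of the embedding of \cite{HMSW}. The combinatorics is modeled on parking functions and the burning algorithm \cite{Dh,PS}, and on monomial bases for vertex algebras \cite{Ge,Roi}.

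Section 2 constructs a trace form and states the geometric results that we quote. Section 3 proves Theorem \ref{mainthm2}(1) and describes the effect of adding loops. Section 4 shows that the $\theta_B$ span the cocenter, and Section 5 completes the proofs of both theorems. Section 6 contains two applications, to the center conjecture (Theorem \ref{app1}) and to the cohomology ring of $\MM_{\Lam,\alpha}$ (Theorem \ref{app2}).

\section{Preliminaries}

Let $\bR$ be the polynomial ring over $\Z$ in the coefficients of the $P_{ij}$ and the non-leading coefficients of the $f_i$, with the coefficients of $u^{h_{ij}}$ and $v^{h_{ij}}$ inverted. Every system of parameters is a specialization of the one over $\bR$. If all $h_{ii}\geq1$, there is likewise a universal ring $\bRw$ for wreath type. To define it, write the top component of $P_{ii}$ as $u-v$ times a generic form of degree $h_{ii}-1$ whose extreme coefficients are inverted. Both rings are domains.

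We write elements of $\Loc\rtimes\Sn_n$ as $g=\sum_wg_ww$. Put
$$
\Inv(w)=\{(k,l)\mid k<l,\ w^{-1}(k)>w^{-1}(l)\},\qquad \zeta_w=\prod_{(k,l)\in\Inv(w)}\zeta_{kl}.
$$
Define $p_w$ and $d_w$ in the same way, and let $D=\prod_{k<l}d_{kl}$. Comparing the contributions of each pair $k<l$ gives
\begin{equation}\label{cocycle}
\zeta_y\cdot y(\zeta_{y'})=\zeta_{yy'}\prod_{(k,l)\in\Inv(y)\setminus\Inv(yy')}\zeta_{kl}\zeta_{lk}\qquad(y,y'\in\Sn_n),
\end{equation}
and the same holds with $p$ in place of $\zeta$. In particular $\tau_w\in\zeta_ww+\sum_{y<w}\Loc\,y$, where $<$ is the Bruhat order.

The next lemma is standard. Its proof follows \cite{GKV}.

\begin{lem}\label{pbw}
We have $\HH_\alpha=\bigoplus_w\Pol\,\tau_w$, and $g_w\in p_wD^{-1}\Pol$ for all $g\in\HH_\alpha$. The algebras $\HH_\alpha$ and $\HH_\alpha^\Lam$ and their cocenters commute with base change.
\end{lem}

\begin{proof}
By triangularity, the $\tau_w$ are linearly independent over $\Pol$ for every $R$. So it is enough to prove the first sentence for $R=\bR$. The rest then follows by specialization and right exactness of the tensor product.

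Let $\mathscr N$ be the algebra obtained by replacing every $P_{ij}$ by $1$. It is the KLR algebra of a quiver without arrows, and hence a matrix algebra over a tensor product of nil Hecke algebras. Thus every $g\in\mathscr N$ satisfies $Dg_w\in\Pol$ for all $w$, and $d_wg_w\in\Pol$ when $w$ has maximal length subject to $g_w\neq0$. Clearly $\HH_\alpha\subseteq\mathscr N$. By \eqref{cocycle}, $\bigoplus_wp_w\Pol[D^{-1}]w$ is a subalgebra, and it also contains $\HH_\alpha$.

Over $\bR$ the elements $p_w$ and $D$ are coprime in each factor of $\Pol$. Hence $g_w\in p_wD^{-1}\Pol$ for $g\in\HH_\alpha$, and $g_w\in\zeta_w\Pol$ for $w$ of maximal length in the support of $g$. Subtracting a multiple of $\tau_w$ and repeating shows that the $\tau_w$ span.
\end{proof}

Each component of $p_{kl}$, $d_{kl}$ or $f(x_k)$ has a unit of $R$ as leading coefficient in its variable of largest index. It is therefore invertible in the ring of iterated Laurent series $R((x_1^{-1}))\cdots((x_n^{-1}))$. For $F\in\Loc$, let $\Res F\in R$ be the sum over $\nu$ of the coefficient of $(x_1\cdots x_n)^{-1}$ in the expansion of the $\nu$-component of $F$. Define
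\begin{equation}\label{trace}
\tr(g)=\Res(\omega\, g_1),\qquad\text{where}\quad\omega=\Bigl(\prod_kf(x_k)\prod_{k\neq l}\zeta_{kl}\Bigr)^{-1}.
\end{equation}
Here $g_1$ is the coefficient of the identity of $\Sn_n$. Note that $\omega$ is $\Sn_n$-invariant.

\begin{lem}\label{istrace}
We have $\tr(gg')=\tr(g'g)$ for $g,g'\in\HH_\alpha$, and $\tr$ factors through $\HH_\alpha^\Lam$.
\end{lem}

\begin{proof}
The identity is clear for $g'\in\Pol$. Let $g'=\tau_k$ and $s=s_k$. Then
$$
\omega\,(g\tau_k-\tau_kg)_1=G-s(G),\qquad G=\omega\, g_s\,\zeta_{k+1,k}.
$$
By Lemma \ref{pbw}, $G$ can be written with a denominator which is a product of elements $f(x_l)$, $p_{ll'}$ and $d_{ll'}$ with $\{l,l'\}\neq\{k,k+1\}$. These are already invertible in the subring
$$
R((x_1^{-1}))\cdots((x_{k-1}^{-1}))[[x_k^{-1},x_{k+1}^{-1}]][x_k,x_{k+1}]((x_{k+2}^{-1}))\cdots((x_n^{-1})).
$$
Exchanging $x_k$ and $x_{k+1}$ is an automorphism of this subring, and it preserves the coefficient of $(x_1\cdots x_n)^{-1}$. So $\Res G=\Res s(G)$, which proves the identity.

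The expansion of $f(x_1)\omega g_1$ lies in $R[x_1]((x_2^{-1}))\cdots((x_n^{-1}))$, so $\tr(f(x_1)g)=0$. Being a trace, $\tr$ then vanishes on the two-sided ideal generated by $f(x_1)$.
\end{proof}

We call $P_{ij}=(u-v)^{h_{ij}}$, $f_i=u^{\Lam_i}$ the \emph{standard parameters}. If $\Gamma$ has no loops, they give the usual graded cyclotomic KLR algebra. The ring $\Sym$ is a tensor product over $i\in I$ of rings of symmetric polynomials in $\alpha_i$ variables. It maps to the center of $\HH_\alpha^\Lam$. It also maps to the cohomology of $\MM_{\Lam,\alpha}$, by evaluation at the Chern roots of the tautological bundles $V_i$.

\begin{thm}[{\cite[Theorem A(1)]{HMSW}}]\label{hmsw}
Suppose that $\Gamma$ has no loops, that $R=K$ is a field and that the parameters are standard. Then $H^*(\MM_{\Lam,\alpha};K)$ is isomorphic to the image of $\Sym$ in $\HH_\alpha^\Lam$, compatibly with the maps from $\Sym$.
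\end{thm}

For partitions $\lambda,\mu$ put $\langle\lambda,\mu\rangle=\sum_{c,c'}\min(\lambda_c,\mu_{c'})$. Let $\ell(\lambda)$ be the number of parts of $\lambda$, and let $\mathrm{mult}_m(\lambda)$ be the number of parts equal to $m$. For a tuple $\boldsymbol\lambda=(\lambda^i)_{i\in I}$ of partitions put
$$
E_\Lam(\boldsymbol\lambda)=\sum_{i,j}(h_{ij}-\delta_{ij})\langle\lambda^i,\lambda^j\rangle+\sum_i\Lam_i\ell(\lambda^i),
$$
and define
$$
\Phi_\Lam=\sum_{\boldsymbol\lambda}q^{-E_\Lam(\boldsymbol\lambda)}\prod_{i}T_i^{|\lambda^i|}\prod_{m\geq1}\prod_{j=1}^{\mathrm{mult}_m(\lambda^i)}\frac1{1-q^j}.
$$

\begin{thm}[{\cite{Ha}; see also \cite{Wy}}]\label{hausel}
For any finite quiver, loops allowed, $\MM_{\Lam,\alpha}$ has no odd cohomology over $\C$, and
$$
\sum_\alpha\sum_j\dim H^{2j}(\MM_{\Lam,\alpha};\C)\,q^{j-\mathsf d_\alpha}\,T^\alpha=\Phi_\Lam/\Phi_0,
$$
where $\mathsf d_\alpha=\sum_{i,j}(h_{ij}-\delta_{ij})\alpha_i\alpha_j+\sum_i\Lam_i\alpha_i$.
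\end{thm}

\section{Monomial bases and the addition of loops}

In this section we prove Theorem \ref{mainthm2}(1), and then reduce arbitrary parameters to wreath type.

\subsection{Parameters of wreath type}\label{homog}

Give the $x_k$ degree $1$, and give the $e(\nu)$ and the elements of $\Sn_n$ degree $0$. Grade $\bRw$ so that $P_{ij}$ and $f_i$ are homogeneous of degrees $h_{ij}$ and $\Lam_i$. Over $\bRw$ the algebra $\HH^\Lam_\alpha$ is then non-negatively graded, the elements $e(\nu)\tau_w$ are homogeneous, and $\tr$ is a homogeneous map. Let $\bRw_0$ be the degree zero part of $\bRw$, regarded as the quotient by the ideal of positive degree. By the graded Nakayama lemma, a homogeneous set spans $\HH_\alpha^\Lam$, or its cocenter, over $\bRw$ as soon as it does so over $\bRw_0$.

Over $\bRw_0$ we have $f_i=u^{\Lam_i}$ and $\zeta_{kl}\in\Pol$. Moreover
$$
\zeta_{kl}\zeta_{lk}\,e(\nu)=Q_{\nu_k\nu_l}(x_k,x_l)e(\nu),
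$$
where $Q_{ij}(u,v)=Q_{ji}(v,u)$ is homogeneous of degree $N_{ij}$ and the coefficients of $u^{N_{ij}}$ and $v^{N_{ij}}$ are units. Put $\sigma_w=\zeta_ww$. By \eqref{cocycle},
\begin{equation}\label{sigma}
\sigma_y\sigma_{y'}=\Bigl(\prod_{(k,l)\in\Inv(y)\setminus\Inv(yy')}\zeta_{kl}\zeta_{lk}\Bigr)\sigma_{yy'},\qquad \sigma_yF=y(F)\sigma_y\quad(F\in\Pol).
\end{equation}
The product is empty when $\ell(yy')=\ell(y)+\ell(y')$. Since $\sigma_{s_k}=\tau_k+\eps_{k,k+1}\zeta_{k,k+1}$, we get
\begin{equation}\label{tausigma}
\HH_\alpha=\bigoplus_w\Pol\,\sigma_w,\qquad\tau_w\in\sigma_w+\sum_{y<w}\Pol\,\sigma_y .
\end{equation}

\begin{prop}\label{basis}
For parameters of wreath type, Theorem \ref{mainthm2}(1) holds and $\tr$ is a symmetrizing form on $\HH_\alpha^\Lam$.
\end{prop}

\begin{proof}
We first work over $\bRw_0$. Fix $w$ and $l$, and let $y=s_{l-1}\cdots s_1$. Then $y(1)=l$ and $\Inv(y)=\{(k,l)\mid k<l\}$. By \eqref{sigma},
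$$
\sigma_yf(x_1)\sigma_{y^{-1}w}=F_{w,l}\,\sigma_w,\qquad F_{w,l}=f(x_l)\prod_{k<l,\ (k,l)\notin\Inv(w)}\zeta_{kl}\zeta_{lk}.
$$
So $F_{w,l}\sigma_w=0$ in $\HH_\alpha^\Lam$. The $\nu$-component of $F_{w,l}$ involves only $x_1,\dots,x_l$. In $x_l$ it has degree $n_l(\nu,w)$ and a unit as leading coefficient. Hence the elements
\begin{equation}\label{sigmaset}
x^ae(\nu)\sigma_w,\qquad 0\leq a_l<n_l(\nu,w),
\end{equation}
span $\HH_\alpha^\Lam$.

Consider their Gram matrix for $\tr$. The block indexed by $(\nu,w)$ pairs only with the block indexed by $(w^{-1}\nu,w^{-1})$. We have $n_l(w^{-1}\nu,w^{-1})=n_{w(l)}(\nu,w)$, so $w$ carries the monomials of the second block onto those of the first. Also $\sigma_w\sigma_{w^{-1}}=\prod_{(k,l)\in\Inv(w)}\zeta_{kl}\zeta_{lk}$. Write $n_l=n_l(\nu,w)$. After reindexing the columns, the pairing of the two blocks has entries
$$
\Res\Bigl(e(\nu)\prod_l\frac{x_l^{\,a_l+n_l-1-a'_l}}{F_{w,l}}\Bigr),\qquad 0\leq a_l,a_l'<n_l .
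$$
Take the residue first in $x_n$, then in $x_{n-1}$, and so on. The entry is a unit if $a=a'$. It is zero if $a_l<a'_l$ at the largest $l$ for which $a_l\neq a'_l$. So the Gram matrix is invertible. Thus \eqref{sigmaset} is a basis and $\tr$ is symmetrizing. By \eqref{tausigma} and induction on $\ell(w)$, the set in Theorem \ref{mainthm2}(1) also spans. It has the same cardinality, so it is a basis too.

By the graded Nakayama lemma this set spans over $\bRw$. Its Gram determinant is homogeneous and maps to a unit of $\bRw_0$. It therefore has degree zero and is itself a unit. This proves the proposition over $\bRw$, and the general case follows by specialization.
\end{proof}

\subsection{Adding loops}

Let $\Gamma$ be arbitrary, and let $\Gamma^+$ be obtained from it by adding one loop at each vertex. From the universal parameters for $\Gamma$ we define parameters for $\Gamma^+$ over $\bR[\hbar]$ by
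$$
P^+_{ii}=(u-v+\hbar)P_{ii},\qquad P^+_{ij}=P_{ij}\quad(i\neq j),\qquad f_i^+=f_i .
$$
They are of wreath type. Let $A$ and $A^+$ be the cyclotomic algebras of $\Gamma$ over $\bR$ and of $\Gamma^+$ over $\bR[\hbar]$. The ring $S=\bR((\hbar^{-1}))$ is faithfully flat over the Noetherian ring $\bR$.

\begin{prop}\label{factor}
The algebra $A$ is finite over $\bR$. The algebra $A_S$ is a direct factor of $A^+_S$, and $\tr$ is a symmetrizing form on $A_S$.
\end{prop}

\begin{proof}
Put $\Delta_{kl}=\eps_{kl}(x_k-x_l+\hbar)+1-\eps_{kl}$ and $\Delta=\prod_{k\neq l}\Delta_{kl}$. The element $\Delta$ is symmetric, and it is monic as a polynomial in $\hbar$. We have $\tau_k^+=\Delta_{k,k+1}\tau_k$. So the quiver Hecke algebra of $\Gamma^+$ is a subalgebra of $\HH_\alpha[\hbar]$, and the two become equal when $\Delta$ is inverted. This gives a homomorphism $\pi:A^+\to A[\hbar]$ which fixes the $x_k$ and becomes an isomorphism when $\Delta$ is inverted.

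By Proposition \ref{basis}, $A^+$ is finite over $\bR[\hbar]$. Applying $\pi$ and setting $\hbar=0$ shows that each $x_k\in A$ is integral over $\bR$. By Lemma \ref{pbw}, $A$ is finite. Thus $A_S=A((\hbar^{-1}))$, and $\Delta$ is invertible in this ring. Hence $A_S=A_S^+[\Delta^{-1}]$.

Since $A_S$ is finite over $S$, the element $\Delta^{-1}$ is integral over $S$. So $\Delta^{-1}=\varphi(\Delta)$ in $A_S$ for some polynomial $\varphi$ over $S$. It follows that $\Delta^j(1-\Delta\varphi(\Delta))=0$ in $A_S^+$ for some $j\geq1$. Then $e=(\Delta\varphi(\Delta))^j$ is a central idempotent, $\Delta$ is invertible on $eA_S^+$, and $\Delta$ is nilpotent on $(1-e)A_S^+$. Therefore $\pi$ restricts to an isomorphism $eA_S^+\cong A_S$.

Finally $\omega^+=\omega/\Delta$, so $\tr(\pi(g))=\tr^+(\Delta g)$. The form $\tr^+$ is symmetrizing on $eA_S^+$, where $\Delta$ is a central unit. So $\tr$ is symmetrizing on $A_S$.
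\end{proof}

\section{Cyclic shifts and the exchange relation}

Our aim here is to show that the $\theta_B$ span the cocenter. Until the last step we work over $\bRw_0$, in the notation of \S\ref{homog}. The sign $\equiv$ denotes equality in $\Tr(\HH_\alpha^\Lam)$.

If $w\nu\neq\nu$, then $Fe(\nu)\sigma_w\equiv0$ for all $F\in\Pol$. So we only need the case where $\nu$ is constant on the cycles of $w$. A \emph{marked permutation} is a permutation $w$ whose cycles are numbered $1,\dots,r$ and have colors $i_1,\dots,i_r\in I$, such that the resulting sequence $\nu$ lies in $I^\alpha$. Conjugation transports markings. For $F\in\bRw_0[z_1,\dots,z_r]$, let $[F;w]$ be the class of
$$
F(x_{k_1},\dots,x_{k_r})\,e(\nu)\,\sigma_w ,
$$
where $k_c$ is any point of the $c$-th cycle. The choice of these points does not matter, because $x_{w(k)}G\sigma_w=G\sigma_wx_k\equiv x_kG\sigma_w$ for $G\in\Pol$.

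The \emph{increasing cycle} on a set $\{k_1<\dots<k_m\}$ is $k_1\mapsto k_2\mapsto\dots\mapsto k_m\mapsto k_1$. A permutation is \emph{standard} if its cycles are increasing cycles on intervals. Equivalently, it is a subword of $s_1s_2\cdots s_{n-1}$. The first lemma is the usual reduction by cyclic shifts, as in \cite{GP,HS}.

\begin{lem}\label{reduce}
The classes $[F;w]$ with $w$ standard span $\Tr(\HH_\alpha^\Lam)$.
\end{lem}

\begin{proof}
We show by descending induction on $k$ that the cocenter is spanned by the elements $G\sigma_w\sigma_y$, where $G\in\Pol$, $w\in\Sn_k$, and $y$ is a subword of $s_k\cdots s_{n-1}$. For $k=n$ this is \eqref{tausigma}. Let $k>1$. Write $w=w'tw''$ with $w',w''\in\Sn_{k-1}$ and $t\in\{1,s_{k-1}\}$, so that the lengths add. Then $\sigma_{w''}$ commutes with $\sigma_y$, and by \eqref{sigma}
$$
G\sigma_w\sigma_y=G\sigma_{w'}\sigma_{ty}\sigma_{w''}\equiv\sigma_{w''}G\sigma_{w'}\sigma_{ty}\in\Pol\,\sigma_{w''w'}\sigma_{ty}.
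$$
The case $k=1$ is the lemma.
\end{proof}

\begin{lem}[Exchange relation]\label{exchange}
Let $w$ be a standard marked permutation. Let $c$ and $c'$ be adjacent cycles, of lengths $m$ and $m'$, and let $w^*$ be the standard marked permutation in which their order is reversed. If $F$ is divisible by $Q_{i_ci_{c'}}(z_c,z_{c'})^{\min(m,m')}$, then $[F;w]=[F;w^*]$.
\end{lem}

\begin{proof}
The statement is symmetric in $c,c'$ and in $w,w^*$. So we may assume that $m\leq m'$ and that $c$ precedes $c'$ in $w$. Write $Q=Q_{i_ci_{c'}}(z_c,z_{c'})$.

\smallskip
\emph{Step 1: shuffles.} Divide the interval occupied by the two cycles into subsets $\{k_1<\dots<k_m\}$ and $\{l_1<\dots<l_{m'}\}$. Let $y$ be the marked permutation which has the increasing cycles on these subsets as its cycles $c$ and $c'$, and which agrees with $w$ elsewhere. It is determined by the sequence
$$
0\leq\beta_1\leq\dots\leq\beta_m\leq m',\qquad\beta_j=\#\{p\mid l_p<k_j\}.
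$$
The constant sequences $0$ and $m'$ give $w$ and $w^*$. Let
$$
\kappa(y)=\#\{(j,p)\mid l_p<k_j,\ y(l_p)>y(k_j)\}.
$$
Since $y$ permutes each of the two subsets, there are as many pairs with $y(l_p)<y(k_j)$ as with $l_p<k_j$. So $\kappa(y)$ also counts the pairs with $l_p>k_j$ and $y(l_p)<y(k_j)$. Hence $\ell(y)=\ell(w)+2\kappa(y)$.

An index $j<m$ contributes $1$ to $\kappa(y)$ if $0<\beta_j=\beta_{j+1}<m'$, and $0$ otherwise. The index $j=m$ contributes one for each $p$ with $\beta_1\leq p\leq\beta_m$ and $0<p<m'$. It contributes one more if $\beta_1=0$ and $\beta_m=m'$. Suppose that all the differences $\beta_{j+1}-\beta_j$ are $0$ or $1$. Then every $p$ between $\beta_1$ and $\beta_m$ is one of the $\beta_j$, so
$$
\kappa(y)=\#\{j\mid0<\beta_j<m'\}+\begin{cases}1,&\text{if $\beta_1=0$ and $\beta_m=m'$,}\\0,&\text{otherwise.}\end{cases}
$$
In both cases $\kappa(y)\leq m$.

\smallskip
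\emph{Step 2: a path from $w$ to $w^*$.} Start from the sequence $(1-m,2-m,\dots,0)$. Add $1$ to its entries one at a time, from left to right, and repeat this sweep $m+m'-1$ times. Consecutive differences are $0$ or $1$ at every moment. Truncating the entries to the interval $[0,m']$ gives a path of shuffles from $w$ to $w^*$, along which $\kappa\leq m$. Each nontrivial step raises one $\beta_j$ by $1$. It is therefore conjugation by a simple reflection $s=s_k$, where one of $k,k+1$ lies in $c$ and the other lies in $c'$.

\smallskip
\emph{Step 3: one step of the path.} Write $F=Q^mF'$. It is enough to show that $[Q^{m-\kappa(y)}F';y]$ does not change in a step $y\mapsto y'=sys$. Let $G\in\Pol$.

Suppose that the lengths differ, say $\ell(y)=\ell(y')+2$. Then
$$
G\sigma_y=G\sigma_s\sigma_{y'}\sigma_s\equiv s(G)\sigma_s^2\sigma_{y'}.
$$
Since $\sigma_s^2=\zeta_{k,k+1}\zeta_{k+1,k}$, this says that $[F'';y]=[QF'';y']$ for every $F''$. As $\kappa(y)=\kappa(y')+1$, this is what we need.

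Suppose that $\ell(y)=\ell(y')$ and that $y\neq y'$ as permutations. By the exchange condition $\ell(sy)\neq\ell(ys)$. Interchanging $y$ and $y'$ if necessary, we may assume $\ell(sy)<\ell(y)$. Then $G\sigma_y=G\sigma_s\sigma_{sy}\equiv s(G)\sigma_{sy}\sigma_s=s(G)\sigma_{y'}$. So $[F'';y]=[F'';y']$ for every $F''$.

Finally, suppose that $y=y'$ as permutations. Then $y$ preserves $\{k,k+1\}$. These points lie in different cycles, so both are fixed. Hence $m=m'=1$ and $\kappa=0$. In this case $G\sigma_s^2\sigma_y\equiv s(G)\sigma_s^2\sigma_y$, that is, $[QF';y]=[QF';y']$.
\end{proof}

\begin{prop}\label{span}
For parameters of wreath type, the classes of the $\theta_B$, $B\in\PP_\alpha^\Lam$, span $\Tr(\HH^\Lam_\alpha)$.
\end{prop}

\begin{proof}
Let $W=L_1\cdots L_r$ be an admissible word. Let $w$ be the standard marked permutation whose cycles, from left to right, have lengths $m_c$ and colors $i_c$. Put $[W]=[z^a;w]$, with $a$ as in \eqref{exponents}. By Lemma \ref{reduce} the classes $[W]$ span the cocenter over $\bRw_0$. Note that negative values of $b_c$ are allowed here.

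Suppose that $W$ has a lexicographically smaller admissible rearrangement. Let $p$ be the first position at which the two words differ. The rearrangement has in position $p$ a letter $L_j$ with $j>p$ and $L_j<L_p$. Its admissibility at that position says that
$$
a_j\geq M:=\sum_{c=p}^{j-1}N(L_c,L_j).
$$
So we can form the polynomial
$$
F=z^az_j^{-M}\prod_{c=p}^{j-1}Q_{i_ci_j}(z_c,z_j)^{\min(m_c,m_j)}.
$$
It is homogeneous of the same degree as $z^a$. Let $w^*$ be obtained from $w$ by moving the $j$-th cycle to just before the $p$-th. Repeated use of Lemma \ref{exchange} gives $[F;w]=[F;w^*]$.

The monomial $z^a$ occurs in $F$ with a unit coefficient. Any other monomial $z^{a'}$ of $F$ has $a'_c\geq a_c$ for all $c<j$, with at least one strict inequality. So the word of $[z^{a'};w]$ is smaller than $W$. For every monomial $z^{a'}$ of $F$, the word of $[z^{a'};w^*]$ begins with $L_1\cdots L_{p-1}$. Its next letter is $(b',i_j,m_j)$, where $b'\leq b_j$ because $a'_j\geq a_j-M$. So this word is smaller than $W$ too. We conclude that $[W]$ is a linear combination of classes of smaller admissible words. These have the same multiset of pairs $(i_c,m_c)$ and the same value of $\sum_ca_c$, and there are only finitely many such words.

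It therefore suffices to keep the words $W$ that are smallest among their admissible rearrangements. Suppose that such a word has a letter with $b<0$. Since all $N_{ij}\geq0$, moving that letter to the front preserves admissibility. By minimality $b_1<0$. Then $a_1\geq\Lam_{i_1}$, so $[W]=0$. Thus every $[F;w]$ with $w$ standard is a linear combination of classes of minimal words of parking multisets, with the same number of cycles.

Let $W$ be the minimal word of $B\in\PP_\alpha^\Lam$, and let $w$ be its permutation. By \eqref{tausigma}, the class of $\theta_B$ differs from $[W]$ by classes $[F;y]$ with $y<w$. Each such $y$ is standard and has more cycles than $w$. By descending induction on the number of cycles, the $\theta_B$ span over $\bRw_0$. They are homogeneous, so they span over $\bRw$, and hence over $R$.
\end{proof}

\section{Cocenters of cyclotomic quiver Hecke algebras}

We now count the spanning set, find a matching lower bound, and prove the main theorems.

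\begin{lem}\label{count}
Suppose that every vertex of $\Gamma$ has a loop. Then $|\PP_\alpha^\Lam|=\chi(\MM_{\Lam,\alpha})$.
\end{lem}

\begin{proof}
In this proof all letters have $b\geq0$. For a finite multiset $B$ of letters, let $\lambda^i$ be the partition formed by the lengths $m$ of its letters of color $i$. Let $b(B)$ be the sum of the entries $b$, and put $T^B=\prod_iT_i^{|\lambda^i|}$. Then
$$
E_\Lam(B):=E_\Lam(\boldsymbol\lambda)=\sum_{c<c'}N(L_c,L_{c'})+\sum_c\bigl(\Lam_{i_c}+(h_{i_ci_c}-1)m_c\bigr).
$$
Multisets of $p$ non-negative integers have generating function $\prod_{j=1}^p(1-q^j)^{-1}$. Hence $\Phi_\Lam=\sum_Bq^{b(B)-E_\Lam(B)}T^B$.

For a letter $L=(b,i,m)$ and a multiset $C$, put $\Lam_C(L)=\Lam_i+\sum_{L'\in C}N(L',L)$. This does not depend on $b$, and it weakly increases with $C$. We claim that each $B$ has a unique decomposition $B=B'\sqcup B''$ in which $B'$ is parking and every letter $L$ of $B''$ has $b\geq\Lam_{B'}(L)$.

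For existence, start from $C=\emptyset$ and keep adding unused letters with $b<\Lam_C(L)$ until none is left. For uniqueness, it is enough to show that every admissible word taken from $B$ lies in $B'$. Suppose that an initial segment $C$ lies in $B'$, but that $C$ together with the next letter $L$ does not. Then a copy of $L$ lies in $B''$. So $b\geq\Lam_{B'}(L)\geq\Lam_C(L)$, which contradicts admissibility.

Subtract $\Lam_{B'}(L)$ from the entry $b$ of each letter $L$ of $B''$, and call the result $B^\circ$. Then $B\mapsto(B',B^\circ)$ is a bijection onto the pairs consisting of a parking multiset and an arbitrary multiset. Moreover
$$
b(B)-E_\Lam(B)=\bigl(b(B')-E_\Lam(B')\bigr)+\bigl(b(B^\circ)-E_0(B^\circ)\bigr).
$$
So $\Phi_\Lam/\Phi_0$ is the generating function of the parking multisets. Theorem \ref{hausel} now gives
\begin{equation}\label{betti}
\sum_j\dim H^{2j}(\MM_{\Lam,\alpha};\C)\,q^j=\sum_{B\in\PP_\alpha^\Lam}q^{\mathsf d_\alpha+b(B)-E_\Lam(B)},
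\end{equation}
and we set $q=1$.
\end{proof}

Let $K$ be a field. We call the parameters \emph{geometric} if
\begin{equation}\label{geometric}
P_{ij}(u,v)=\prod_{\rho:\,i\to j}(u-v+t_\rho)
\end{equation}
for some scalars $t_\rho\in K$ indexed by the arrows. The $f_i$ may be arbitrary. Such parameters are of wreath type if every vertex has a loop.

Suppose that $K$ is algebraically closed. Let $\tilde\Gamma$ be the quiver with vertex set $I\times K$ and one arrow $(i,\gamma)\to(j,\gamma+t_\rho)$ for each $\rho:i\to j$ and each $\gamma\in K$. Let $\tilde\Lam_{(i,\gamma)}$ be the multiplicity of $\gamma$ as a root of $f_i$. A \emph{lift} of $\alpha$ is a vector $\tilde\alpha\in\N^{I\times K}$ with $\sum_\gamma\tilde\alpha_{(i,\gamma)}=\alpha_i$ for all $i$. We write $\tilde\HH_{\tilde\alpha}^{\tilde\Lam}$ and $\tilde\MM_{\tilde\Lam,\tilde\alpha}$ for the algebra with standard parameters and the variety attached to the full subquiver on the support of $\tilde\alpha$.

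The following lemma is a version of the isomorphisms of \cite{BK,Rou1}.

\begin{lem}\label{blocks}
For geometric parameters over an algebraically closed field, $\HH_\alpha^\Lam\cong\prod_{\tilde\alpha}\tilde\HH^{\tilde\Lam}_{\tilde\alpha}$, where $\tilde\alpha$ runs over the lifts of $\alpha$. The image of $\Sym$ corresponds to the product of the images of the symmetric polynomials.
\end{lem}

\begin{proof}
The maximal ideals of $\Sym$ correspond to the lifts $\tilde\alpha$. By Proposition \ref{factor}, $\HH_\alpha^\Lam$ is finite dimensional. So it is the product of its completions at these ideals, and the same holds for the image of $\Sym$.

Fix $\tilde\alpha$. The completion of $\Pol$ is $\widehat\Pol=\bigoplus_{\tilde\nu}K[[\tilde x_1,\dots,\tilde x_n]]e(\tilde\nu)$. Here $\tilde\nu=((\nu_k,\gamma_k))_k$ runs over the sequences of weight $\tilde\alpha$, and $\tilde x_k=x_k-\gamma_k$ on $e(\tilde\nu)$. This is also the completion at the origin of the polynomial ring for $\tilde\Gamma$. For both quivers the completed symmetric polynomials are $\widehat\Pol{}^{\Sn_n}$.

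By Lemma \ref{pbw}, the completion of $\HH_\alpha$ is the algebra generated by $\widehat\Pol$ and the $\tau_k$ inside the skew group algebra of $\Sn_n$ over the total ring of fractions of $\widehat\Pol$. By the definition of $\tilde\Gamma$ we have $\zeta_{k,k+1}=U\tilde\zeta_{k,k+1}$ for a unit $U\in\widehat\Pol$. So
$$
\tau_k=U\tilde\tau_k-(\eps_{k,k+1}-\tilde\eps_{k,k+1})\zeta_{k,k+1}.
$$
The last term lies in $\widehat\Pol$, because $x_k-x_{k+1}$ is a unit where $\gamma_k\neq\gamma_{k+1}$. Hence the two completed quiver Hecke algebras are equal. Their cyclotomic ideals are equal as well, since $f(x_1)$ and $\tilde f(\tilde x_1)$ differ by a unit. Finally, $\tilde\HH^{\tilde\Lam}_{\tilde\alpha}$ is graded and finite dimensional. So the $\tilde x_k$ are nilpotent in it, and it equals its completion.
\end{proof}

We call geometric parameters \emph{generic} if $K=\C$, the $t_\rho$ are linearly independent over $\Q$, and $f_i=u^{\Lam_i}$. Then $\tilde\Gamma$ has no loops. Let $\TT$ be the torus with one factor $\C^\times$ for each arrow of $\Gamma$. It acts on $\MM_{\Lam,\alpha}$ by scaling each arrow and its opposite by inverse scalars. By \cite[\S2.3]{MO},
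\begin{equation}\label{fixed}
\MM_{\Lam,\alpha}^{\TT}=\bigsqcup_{\tilde\alpha}\tilde\MM_{\tilde\Lam,\tilde\alpha}.
\end{equation}
On each piece $V_i$ restricts to $\bigoplus_\gamma V_{(i,\gamma)}$. We normalize the action so that the element $t=(t_\rho)\in\Lie\TT$ acts on $V_{(i,\gamma)}$ by $\gamma$.

\begin{lem}\label{lower}
For any $\Gamma$ and generic geometric parameters, the image of $\Sym$ in $\HH_\alpha^\Lam$ has dimension $\chi(\MM_{\Lam,\alpha})$.
\end{lem}

\begin{proof}
By Lemma \ref{blocks} and Theorem \ref{hmsw}, the dimension is $\sum_{\tilde\alpha}\dim H^*(\tilde\MM_{\tilde\Lam,\tilde\alpha};\C)$. There is no odd cohomology, so by \eqref{fixed} this equals $\chi(\MM_{\Lam,\alpha}^\TT)=\chi(\MM_{\Lam,\alpha})$.
\end{proof}

Recall that a symmetrizing form on an $R$-algebra $A$ gives an isomorphism
\begin{equation}\label{dual}
Z(A)\cong\Hom_R(\Tr(A),R),\qquad z\mapsto\tr(z\,\cdot\,).
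\end{equation}

\begin{proof}[Proof of Theorem \ref{mainthm2}]
Part (1) is Proposition \ref{basis}. For (2) we may take $R=\bRw$. Let $\mathbf K$ be its field of fractions, and put $\chi=\chi(\MM_{\Lam,\alpha})$. Generic geometric parameters are a specialization of the parameters over $\bRw$. By Lemma \ref{lower}, there are $\chi$ symmetric polynomials with integer coefficients whose images are linearly independent at that specialization. Since $\HH_\alpha^\Lam$ is free over $\bRw$, their images are also linearly independent over $\mathbf K$. By \eqref{dual},
$$
\dim\Tr(\HH^\Lam_{\alpha,\mathbf K})=\dim Z(\HH^\Lam_{\alpha,\mathbf K})\geq\chi .
$$
By Proposition \ref{span} and Lemma \ref{count}, the $\theta_B$ form a spanning family with $\chi$ members. So they are linearly independent over $\mathbf K$, and they form a basis over $\bRw$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm1}]
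We use the notation of Proposition \ref{factor}. By that proposition and Theorem \ref{mainthm2}, the modules $A_S$ and $\Tr(A_S)$ are direct summands of free $S$-modules. By faithfully flat descent, $A$ and $\Tr(A)$ are finitely generated projective $\bR$-modules, and $\tr$ is a symmetrizing form on $A$. Finitely generated projective modules over rings $\Z[X_1^{\pm1},\dots,X_j^{\pm1},Y_1,\dots,Y_k]$ are free \cite{Sw}, and $\bR$ is such a ring. Specializing gives (1), and shows that the cocenter is free of a rank that does not depend on $R$ or on the parameters. By \eqref{dual}, the center is free of the same rank and commutes with base change.

It remains to compute the dimension of the center for generic geometric parameters. Only finitely many factors in Lemma \ref{blocks} are nonzero. Extend the $t_\rho$ to generic geometric parameters for $\Gamma^+$ in such a way that no new arrow of the covering quiver joins two vertices in the support of one of these factors. Then each of them is also a factor of the algebra of $\Gamma^+$.

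For $\Gamma^+$, Theorem \ref{mainthm2} and Lemmas \ref{count} and \ref{lower} show that the center and the image of $\Sym$ have the same dimension. So they are equal. By Lemma \ref{blocks} the same holds in each factor, and hence for $\Gamma$. Lemma \ref{lower} now shows that the center has dimension $\chi(\MM_{\Lam,\alpha})$.
\end{proof}

\section{Centers and the cohomology of quiver varieties}

The center conjecture predicts that the center of a cyclotomic KLR algebra is the image of the symmetric polynomials; see \cite{HMSW,SVV,We}. Our first application decides the question for geometric parameters on an arbitrary quiver.

\begin{thm}\label{app1}
Let $K$ be any field, and let the $P_{ij}$ be as in \eqref{geometric}. The following are equivalent:
\begin{enumerate}
\item $\Sym\to Z(\HH_\alpha^\Lam)$ is surjective for all $\alpha$, $\Lam$ and $(f_i)$;
\item $t_\rho\neq0$ for every loop $\rho$.
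\end{enumerate}
\end{thm}

\begin{proof}
Surjectivity is unaffected by extending $K$, so we may apply Lemma \ref{blocks} over its algebraic closure. If (2) holds, then $\tilde\Gamma$ has no loops. By Theorem \ref{hmsw}, the symmetric polynomials in $\tilde\HH^{\tilde\Lam}_{\tilde\alpha}$ span a space of dimension $\dim H^*(\tilde\MM_{\tilde\Lam,\tilde\alpha};K)\geq\chi(\tilde\MM_{\tilde\Lam,\tilde\alpha})$. By Theorem \ref{mainthm1} this space is the whole center. So (1) holds.

Suppose that exactly $g\geq1$ loops at some vertex $i$ have $t_\rho=0$. Take $f_i=u$, and let $\alpha$ be supported at $i$ with $\alpha_i=2$. One factor in Lemma \ref{blocks} is the algebra of one vertex with $g$ loops, with standard parameters, $\Lam=1$ and $n=2$. By \eqref{sigmaset} it has the basis $1,x_2,\dots,x_2^{2g-2},\sigma_{s_1}$. Since $x_1=0$, we have $x_2\sigma_{s_1}=\sigma_{s_1}x_2=0$. So $\sigma_{s_1}$ is central and is not in the image of $\Pol$. Thus (1) fails.
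\end{proof}

Condition (2) is empty when $\Gamma$ has no loops. In that case the theorem says that the embedding of Theorem \ref{hmsw} is onto the center, which removes the restrictions on the graph and on the characteristic in \cite[Theorem A(3)]{HMSW}. When a loop parameter vanishes, the symmetric polynomials can be too few, but by Theorem \ref{mainthm1} the center keeps its dimension.

Our second application concerns the ring structure. Lehn--Sorger \cite{LS} and Vasserot \cite{Va} identified the cohomology ring of the Hilbert scheme of $n$ points in the plane with an associated graded ring of $Z(\C\Sn_n)$. This was extended to the Jordan quiver with arbitrary framing in \cite{SVV}. The same description holds for every quiver.

\begin{thm}\label{app2}
Take generic geometric parameters. Filter $Z(\HH_\alpha^\Lam)$ by the images of the symmetric polynomials of degree at most $j$, for $j\geq0$. Then
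$$
\gr Z(\HH_\alpha^\Lam)\cong\bigoplus_jH^{2j}(\MM_{\Lam,\alpha};\C)
$$
as graded algebras.
\end{thm}

\begin{proof}
The filtration is exhaustive by Theorem \ref{app1}. Since odd cohomology vanishes, $H^*_\TT(\MM_{\Lam,\alpha})$ is free over $\C[\Lie\TT]$. By the theorem of McGerty and Nevins \cite{MN}, it is generated as an algebra over $\C[\Lie\TT]$ by the Chern classes of the $V_i$. So its fiber $\mathcal E$ at the point $t$ is a quotient of $\Sym$, and $\gr\mathcal E\cong H^*(\MM_{\Lam,\alpha};\C)$ for the filtration by degree.

No nontrivial character of $\TT$ vanishes at $t$. So the localization theorem and \eqref{fixed} give $\mathcal E\cong\prod_{\tilde\alpha}H^*(\tilde\MM_{\tilde\Lam,\tilde\alpha};\C)$. Under this isomorphism the Chern roots of $V_i$ become the Chern roots of the $V_{(i,\gamma)}$, shifted by $\gamma$. This is the substitution $x_k=\tilde x_k+\gamma_k$ of Lemma \ref{blocks}. By Theorem \ref{hmsw}, the surjections from $\Sym$ onto $\mathcal E$ and onto $Z(\HH_\alpha^\Lam)$ therefore have the same kernel. So $\mathcal E\cong Z(\HH_\alpha^\Lam)$ as filtered algebras.
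\end{proof}

\end{document}
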